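\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ev}{\mathrm{ev}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Real zero sets of polynomials of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider homogeneous polynomials of degree $d$ in $n+1$ variables whose coefficients are integers with $\tau$ bits, $\log d\le\tau\le d$. We prove that the largest total Betti number of their zero sets on $S^n$ has order exactly $(d^n\tau)^{n/(n+1)}$. The same holds for the number of real solutions of a system of $n$ equations. This extends the Schmidt--Schur bound on real roots to every dimension. It also shows that rich topology, which is exponentially rare for random polynomials, never occurs when $\tau=o(d)$. For nonsingular zero sets the answer is smaller by a power of $d/\tau$, and we determine it up to one logarithm. For example, with coefficients of polynomial size, a plane curve can have $d^{4/3+o(1)}$ components, a nonsingular one can have $d^{5/4+o(1)}$, and neither can have more.
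\end{abstract}

\maketitle

\section{Introduction}

How complicated can the zero set of a real polynomial be? In terms of the degree $d$ the answer is classical: on $S^n$ the sum of the Betti numbers is $O(d^n)$ \cite{Milnor}, and this order is attained. Random Algebraic Geometry has shown that the extremal examples are very special. Gayet and Welschinger \cite{GW1} proved that maximal curves are exponentially rare for the Kostlan measure, and Ancona \cite{Ancona} extended this to hypersurfaces of real varieties. Diatta and Lerario \cite{DL} proved that a Kostlan polynomial can usually be replaced by one of much lower degree without changing the topology of its zero set. They deduced that Betti numbers of order $d^n$, and nests of depth of order $d$, have exponentially small probability.

These results say nothing about a given polynomial. In particular they do not cover the polynomials which are the input of an algorithm, whose coefficients are integers of moderate length. In this paper we study the \emph{worst case} over this class.

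In one variable the problem goes back to Bloch and P\'olya \cite{BP}. Schmidt and Schur proved that a polynomial of degree $d$ with integer coefficients bounded by $H$ has $O(\sqrt{d\log(dH)})$ distinct real roots, see \cite{Schur,ET}. For $H=1$ the true order is $\sqrt d$, by work of Borwein, Erd\'elyi and K\'os \cite{BEK} and of Jacob and Nazarov \cite{JN}.

In several variables the closest result that we know is due to D'Andrea, Galligo and Sombra \cite{DGS}. Write $\tau=\log(dH)$. For integer systems whose directional resultants do not vanish, their equidistribution theorem bounds the number of positive solutions by $d^n(\tau/d)^{1/3}$, up to logarithms. They ask whether the exponent in that theorem can be raised to $1/2$. We show that for real solutions the correct exponent is larger still: it is $n/(n+1)$.

For a homogeneous polynomial $P$ in $n+1$ variables we write $p=P|_{S^n}$ and denote by $Z(p)\subset S^n$ its zero set. We write $b(\cdot)$ for the sum of the $\Z_2$-Betti numbers. Let $\mathcal P_{n,d}(H)$ be the set of nonzero such $P$ of degree $d\ge2$ with integer coefficients in $[-H,H]$.

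\begin{thmA}[Arithmetic Thom--Milnor bound]
For every $n\ge1$ there are $c,C>0$ such that for all $1\le H\le e^d$:
\[
c\,\big(d^n\log(2H)\big)^{\frac n{n+1}}\le\max_{P\in\mathcal P_{n,d}(H)}b(Z(p))\le C\,\big(d^n\log(dH)\big)^{\frac n{n+1}}.
\]
\end{thmA}

The two sides have the same order as soon as $H\ge d^{\varepsilon}$ for a fixed $\varepsilon>0$.

Hilbert's Sixteenth Problem concerns nonsingular zero sets. As in \cite{DL}, we call $Z(p)$ \emph{nonsingular} if $p$ and its spherical gradient have no common zero on $S^n$. With real coefficients this restriction does not change the order of the maximum. With bounded integer coefficients it does.

\begin{thmB}[Nonsingular hypersurfaces]
For every $n\ge2$ there are $c,C>0$ such that for all $d^C\le H\le e^d$, with $\tau=\log H$:
\[
c\,d^n\Big(\frac\tau d\Big)^{1-\frac1{2n}}\le\max_{\substack{P\in\mathcal P_{n,d}(H)\\ Z(p)\ \mathrm{nonsingular}}}b(Z(p))\le C\,d^n\Big(\frac\tau d\Big)^{1-\frac1{2n}}\log\frac{2d}\tau .
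\]
\end{thmB}

The upper bounds come from a low degree approximation, in which arithmetic replaces probability. Put $K=(d^n\tau)^{1/(n+1)}$. An integer system can be extremely close to the discriminant. However, by the product formula, all but $O(K^n)$ of its nondegenerate real solutions have Jacobian at least $e^{-K}$ in absolute value and lie within $O(K/d)$ of a point $(\pm1,\dots,\pm1)$ (Proposition \ref{prop:heights}). Near these points we truncate the Lagrange interpolation polynomials of the solutions to degree $O(K)$. They remain linearly independent, so there are $O(K^n)$ of them (Proposition \ref{prop:local}). Nonsingularity gives a further gain because it prevents the equation from being very small on an open set (Proposition \ref{prop:discs}).

For the lower bounds we put a discrete gaussian measure on pairs of integer polynomials. A counting argument gives a scale at which the difference of the pair has $cK^n$ degrees of freedom. This forces its jets to be nondegenerate at $cK^n$ separated points (Proposition \ref{prop:jets}). A sum of boundedly many such differences then has a prescribed local shape near many of these points (Proposition \ref{prop:main}). This last step is modelled on the barrier method \cite{NS,GW2}.

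\subsection{Consequences}
By Theorem A, for small fixed $\alpha>0$ and large $d$, the least bit size needed to reach total Betti number $\alpha d^n$ has order $\alpha^{1+1/n}d$. In particular maximal hypersurfaces need exponentially large coefficients. We also obtain the following statements.

(Theorems \ref{thm:bezout} and \ref{thm:lower} below) The two bounds of Theorem A hold for the largest number of nondegenerate real solutions of $n$ equations in $n$ variables.

(Theorem \ref{thm:lower} below) Every closed hypersurface of $\R^n$ appears $cd^{n^2/(n+1)}$ times in the zero set of some polynomial of degree $d$ with coefficients in $\{-1,0,1\}$.

(Theorems \ref{thm:depth} and \ref{thm:curves} below) If the coefficients have size polynomial in $d$ and $Z(p)$ is nonsingular, every nest has depth $O(\sqrt{d\log d})$. For $n=2$ the pair $(S^2,Z(p))$ can always be realized in degree $d^{7/8+o(1)}$.

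\begin{remark}
Some gaps remain. For bounded $H$ the two sides of Theorem A differ by $(\log d)^{n/(n+1)}$. We do not know whether a logarithm is needed in Theorem B, and its examples may have non-real singular points. We obtain a worst case version of the approximation theorem of \cite{DL} only for curves, and we do not claim that the exponent $7/8$ is optimal.
\end{remark}

\section{Spaces of polynomials and norms}

The letters $c,C$ denote positive constants which may change from line to line. They depend only on $n$ and on other data declared to be fixed.

We say that a polynomial has \emph{size} $(d,\tau)$ if it has degree at most $d$ and integer coefficients bounded by $e^\tau$. When we use this term we always assume $d\ge2$ and $\tau\ge\log d$. The sum $\|f\|_1$ of the absolute values of the coefficients is then at most $e^{C\tau}$.

We write $|x|=\max_i|x_i|$ for $x\in\C^n$, $\D_r=\{|x|\le r\}$ and $I=[-\frac12,\frac12]$. Exponentials of vectors are taken coordinatewise. If $F$ is holomorphic near $\D_1$, we denote by $\|F\|$ the $\ell^2$-norm of its Taylor coefficients. It is the $L^2$-norm of $F$ on the unit torus, so $\|F\|\le\max_{\D_1}|F|$. We denote by $T_kF$ the sum of the terms of degree less than $k$.

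\begin{prop}\label{prop:taylor}
\emph{(i)} $\|F-T_kF\|_{C^1(\D_{1/2})}\le C(2/3)^k\|F\|$.

\emph{(ii)} Let $F$ be holomorphic near $\D_3$ and $K>0$. If $\max_{\D_3}|F|\le e^K$ and $\max_{\D_2}|F|\ge e^{-K}$, then $\max_{I^n}|F|\ge e^{-CK}$.
\end{prop}

\begin{proof}
Part (i) follows from Cauchy--Schwarz. For (ii), the harmonic measure of $I$ in the disc of radius $3$ is at least some $\omega>0$ on the disc of radius $2$. Apply the two constants theorem to $G=e^{-K}F$, one variable at a time. This gives $e^{-2K}\le\max_{\D_2}|G|\le(\max_{I^n}|G|)^{\omega^n}$.
\end{proof}

The next statement lets us make generic choices of small size.

\begin{prop}\label{prop:generic}
Let $\Omega\subset\R^s$ be a set with empty interior, defined by a first order formula with a bounded number of variables and of real polynomials, of degree $O(d)$. Then some point with integer coordinates in $[1,d^C]$ is not in $\Omega$.
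\end{prop}

\begin{proof}
By quantifier elimination \cite[Chapter 14]{BPR}, $\Omega$ is described by the signs of at most $d^C$ nonzero polynomials of degree at most $d^C$. Having empty interior, it lies in the zero set of their product. A nonzero polynomial of degree less than $N$ cannot vanish on all of $\{1,\dots,N\}^s$.
\end{proof}

For the lower bounds we need to know that an integer polynomial is not too small near $(1,\dots,1)$. In one variable this is a theorem of Borwein and Erd\'elyi \cite{BE}. If $F=\sum c_jz^j$ is a complex polynomial with $|c_0|\ge1$ and all $|c_j|\le H$, then
\begin{equation}\label{eq:BE}
\max_{|\varphi|\le a}|F(e^{i\varphi})|\ge\exp\big(-Ca^{-1}\log(2H)\big)\qquad(0<a\le1).
\end{equation}
A multivariate version with a loss depending on the degree appears in \cite{KMMP}. Related estimates lead to the exponent $n/(n+1)$ in the problem of reconstructing an array from its subarrays \cite{KLS,ZZ}. We need a version with no loss.

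\begin{prop}\label{prop:arcs}
Let $f\in\Z[x_1,\dots,x_n]$ be nonzero, with coefficients bounded by $H$. For every integer $r\ge1$:
\[
\max_{\theta\in\R^n,\ |\theta|\le8/r}|f(e^{i\theta})|\ge\exp\big(-Cr^n\log(2H)\big).
\]
\end{prop}

\begin{proof}
Write $f=\sum a_\alpha x^\alpha$ and $v=(1,r,\dots,r^{n-1})$. Let $\alpha_0$ minimize $\langle v,\alpha\rangle$ on the support of $f$. Put
\[
w(\beta)=\prod_{l=1}^n\Big(\frac{\sin(\pi\beta_l/r)}{\pi\beta_l/r}\Big)^2,\qquad F(z)=\sum_\alpha a_\alpha\,w(\alpha-\alpha_0)\,z^{\langle v,\alpha-\alpha_0\rangle}.
\]
If $\beta\in\Z^n\setminus\{0\}$ and $\langle v,\beta\rangle=0$, the first nonzero coordinate of $\beta$ is a multiple of $r$, so $w(\beta)=0$. Hence $F(0)=a_{\alpha_0}$.

The equation $\langle v,\beta\rangle=j$ determines each $\beta_l$ modulo $r$ once $\beta_1,\dots,\beta_{l-1}$ are given. Each factor of $w$ has sum $1$ over every residue class modulo $r$. So all coefficients of $F$ are bounded by $H$.

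Finally, $w$ is the Fourier transform of a probability measure $\varrho$ on the cube $|\theta|\le2\pi/r$. Therefore
\[
|F(e^{i\varphi})|\le\int|f(e^{i(\theta+\varphi v)})|\,d\varrho(\theta).
\]
Apply \eqref{eq:BE} with $a=r^{-n}$. Then $|\theta+\varphi v|\le(2\pi+1)/r<8/r$.
\end{proof}

\section{Heights and stability}

In this section $f_1,\dots,f_n\in\Z[x_1,\dots,x_n]$ have size $(d,\tau)$ and $J$ is their Jacobian determinant. A solution of $f_1=\dots=f_n=0$ is \emph{nondegenerate} if $J$ does not vanish there. Let $W$ be the set of nondegenerate solutions in $(\C^*)^n$. By B\'ezout's inequality $\#W\le d^n$. The same inequality, applied in the coordinate hyperplanes, shows that there are at most $nd^{n-1}$ other nondegenerate solutions.

We use the arithmetic B\'ezout inequality in the following form. If $h(z)$ is the absolute logarithmic Weil height of $(1:z_1:\dots:z_n)$, then
\begin{equation}\label{eq:AB}
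\sum_{z\in W}h(z)\le d^{n-1}\sum_{i=1}^n\log\|f_i\|_1 .
\end{equation}
This is the case of projective space with its canonical metric in \cite[Theorem 1.1 and the bound following it]{MS}. That result covers the isolated solutions of an arbitrary system. It has the following consequence, of a kind familiar in computer algebra (compare \cite{DDRRS}).

\begin{prop}\label{prop:heights}
For every $i$ we have:
\[
\sum_{z\in W}\big|\log|z_i|\big|\le Cd^{n-1}\tau\qquad\text{and}\qquad\sum_{z\in W}\big|\log|J(z)|\big|\le Cd^n\tau .
\]
\end{prop}

\begin{proof}
The set $W$ is a union of Galois orbits. Let $g\in\Z[x]$ have no zero on $W$. Along an orbit $g(z)$ runs equally often through its conjugates, so the average of $|\log|g(z)||$ is at most $h(g(z))+h(1/g(z))=2h(g(z))$. Moreover $h(g(z))\le\deg(g)h(z)+\log\|g\|_1$. Take $g=x_i$ and $g=J$, and use \eqref{eq:AB}, $\deg J\le nd$ and $\|J\|_1\le e^{C\tau}$.
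\end{proof}

Thus most solutions have a Jacobian which is not too small. We now count such solutions in a polydisc.

\begin{prop}\label{prop:local}
Let $k\ge\tau$ and let $\iota$ be an affine automorphism of $\C^n$ with $\iota(\D_1)\subset\D_{\exp(k/d)}$. Put
\[
W'=\{z\in W\cap\iota(\D_{1/2}):\ |J(z)|\ge e^{-k}\}.
\]
\emph{(i)} We have $\#W'\le Ck^n$.

\noindent\emph{(ii)} Suppose that $0<m\le k$, that $|f_1\circ\iota|\le e^m$ on $\D_1$ and that $|f_1(\iota(0))|\ge e^{-m}$. Then $\#W'\le Cmk^{n-1}$.
\end{prop}

The use of Taylor truncation below is in the spirit of the determinant method \cite{BPila}.

\begin{proof}
Changing one variable at a time, write
\[
f_i(x)-f_i(z)=\sum_jf_{ij}(x,z)(x_j-z_j),
\]
where $f_{ij}(z,z)=\partial_jf_i(z)$ and $\|f_{ij}\|_1\le d\|f_i\|_1$. The Bezoutian $B=\det(f_{ij})$ has degree at most $nd$, and $\|B\|_1\le e^{C\tau}$. We have $B(z,z)=J(z)$. If $z'\ne z$ are two solutions, then $z'-z$ is in the kernel of the matrix, so $B(z',z)=0$.

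For $z\in W'$ put $y_z=\iota^{-1}(z)$ and $L_z(y)=B(\iota(y),z)/J(z)$. Then $L_z(y_{z'})=\delta_{zz'}$ and $\|L_z\|\le e^{Ck}$.

Let $\ell=\lceil C_1k\rceil$, with $C_1$ to be chosen. Let $V$ be the space of complex polynomials of degree less than $\ell$, so that $\dim V\le\ell^n$. Consider the linear maps
\[
S:\C^{W'}\to V,\quad e_z\mapsto T_\ell L_z,\qquad\qquad\ev:V\to\C^{W'},\quad u\mapsto(u(y_z))_z .
\]
Since $\#W'\le d^n\le e^{nk}$, Proposition \ref{prop:taylor}(i) gives
\[
\|S\|\le e^{Ck},\qquad\|\ev\circ S-\mathrm{id}\|\le e^{Ck}(2/3)^\ell,
\]
with $C$ independent of $C_1$. For $C_1$ large the second norm is at most $1/4$. Then $S$ is injective, which proves (i).

For (ii) let $F=f_1\circ\iota$ and define $A:V\to V$ by $Au=T_\ell(uF)$. In the monomial basis $A$ is triangular with diagonal entries $F(0)$. Hence $|\det A|\ge e^{-m\dim V}$, while $\|A\|\le e^m$. It follows that the number $s$ of singular values of $A$ smaller than $e^{-k}$ satisfies
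\[
s\le2m\dim V/k\le Cmk^{n-1}.
\]
There is a subspace $V'\subset V$ of codimension $s$ whose elements have the form $v=Au$ with $\|u\|\le e^k\|v\|$. Since $uF$ vanishes at every $y_z$, Proposition \ref{prop:taylor}(i) gives $\|\ev(v)\|\le e^{Ck}(2/3)^\ell\|v\|$ on $V'$, again with $C$ independent of $C_1$.

Let $\Pi$ be the orthogonal projection onto $V'$. For $C_1$ large we get $\|\ev\circ\Pi\circ S\|\le1/4$. So $\ev\circ(\mathrm{id}-\Pi)\circ S$ is invertible. Its rank is at most $s$, whence $\#W'\le s$.
\end{proof}

\section{Upper bounds}

\begin{thm}\label{thm:bezout}
A system of $n$ polynomials of size $(d,\tau)$ in $n$ variables has at most $C(d^n\tau)^{n/(n+1)}$ nondegenerate real solutions.
\end{thm}

\begin{proof}
By B\'ezout's inequality we may assume $\tau\le d$. Then $K=(d^n\tau)^{1/(n+1)}$ lies in $[\tau,d]$. The solutions with a zero coordinate number at most $nd^{n-1}\le CK^n$. By Proposition \ref{prop:heights}, all but $Cd^n\tau/K=CK^n$ points of $W$ satisfy
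\[
|J(z)|\ge e^{-K}\qquad\text{and}\qquad\big|\log|z_i|\big|\le K/d\quad\text{for all }i.
\]
A real point with the second property is within $2K/d$ of some $a\in\{\pm1\}^n$. For each $a$ apply Proposition \ref{prop:local}(i), with $\iota(y)=a+4(K/d)y$ and $k=4K$.
\end{proof}

To treat singular zero sets we apply Morse theory to their complement. The next theorem is the upper bound of Theorem A.

\begin{thm}\label{thm:betti}
If $P\ne0$ is homogeneous of size $(d,\tau)$, then $b(Z(p))\le C(d^n\tau)^{n/(n+1)}$.
\end{thm}

\begin{proof}
Let $f(x)=P(1,x)$, $U=\R^n\setminus\{f=0\}$, $Z=Z(p)$ and $S^{n-1}=S^n\cap\{x_0=0\}$. The complement of $Z\cup S^{n-1}$ consists of two copies of $U$. By the Mayer--Vietoris sequence, Alexander duality and \cite{Milnor}:
\[
b(Z)\le b(Z\cup S^{n-1})+b(Z\cap S^{n-1})\le2b(U)+Cd^{n-1}.
\]
For $a\in\R^n$ the function $\frac12\|x-a\|^2-\log|f(x)|$ is proper and bounded below on $U$. Its gradient is $\Psi-a$, where $\Psi=x-\nabla f/f$. By Sard's theorem and Proposition \ref{prop:generic} we can choose a regular value $a\in\Z^n$ of $\Psi$ with $|a|\le d^C$. The function is then Morse, and its critical points are nondegenerate solutions of
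\[
(x_i-a_i)f-\partial_if=0,\qquad i=1,\dots,n.
\]
This system has size $(d+1,C\tau)$. We conclude by the Morse inequalities and Theorem \ref{thm:bezout}.
\end{proof}

Suppose now that $Z(p)$ is nonsingular, and let $f$ be obtained from $P$ by setting any one variable equal to $1$. The origin of this chart is a real point, so
\begin{equation}\label{eq:origin}
f(0)\ne0\quad\text{or}\quad\nabla f(0)\ne0 .
\end{equation}
This condition is responsible for the difference between Theorems A and B.

\begin{prop}\label{prop:discs}
Let $f$ have size $(d,\tau)$ with $\tau\le d$, and assume \eqref{eq:origin}. Put $m=\sqrt{d\tau}$ and $\delta=m/d$. For every $z\in[-1,1]^n$:

\emph{(i)} there is $a\in\C^n$ with $|a-z|\le2\delta$ and $|f(a)|\ge e^{-Cm}$;

\emph{(ii)} some path from $0$ to $z$ in $[-1,1]^n$ meets $\{f=0\}$ in at most $Cm$ points.
\end{prop}

\begin{proof}
If $f(0)\ne0$, put $\gamma(t)=tz$ and $F=f\circ\gamma$. Otherwise choose $j$ with $\partial_jf(0)\neq0$, and let $u=\pm(1+|z_j|)/2$ with $uz_j\ge0$. Put
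\[
\gamma_j(t)=ut+(z_j-u)t^2,\qquad\gamma_i(t)=z_it^2\quad(i\ne j),\qquad F(t)=f(\gamma(t))/t.
\]
In both cases $\gamma(1)=z$, and on the unit disc $|\gamma|\le1$ and $|\gamma'|\le2$. The polynomial $F$ has degree at most $2d$, it is bounded by $e^{C\tau}$ on the unit circle, and $|F(0)|\ge1/2$.

The mean of $\log|F|$ on the circle is at least $-\log2$. So there is $t_0=e^{i\varphi}$ with $|\varphi|\le\delta$ and $\log|F(t_0)|\ge-C\tau/\delta=-Cm$. The point $a=\gamma(t_0)$ proves (i).

By Jensen's formula at $0$, $F$ has at most $C\tau/\delta$ zeros in $|t|\le1-\delta$. On $|t-t_0|\le4\delta$ we have $|F|\le e^{C\tau}(1+4\delta)^{2d}\le e^{Cm}$. So, by Jensen's formula at $t_0$, it has at most $Cm$ zeros in $|t-t_0|\le2\delta$. These two discs cover $[0,1]$, which proves (ii).
\end{proof}

We can now prove the upper bound of Theorem B.

\begin{thm}\label{thm:smooth}
Let $n\ge2$ and let $P$ be homogeneous of size $(d,\tau)$, with $\tau\le d$. If $Z(p)$ is nonsingular, then
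\[
b(Z(p))\le Cd^n(\tau/d)^{1-\frac1{2n}}\log(2d/\tau).
\]
\end{thm}

\begin{proof}
Let $f(x)=P(1,x)$ and $Y=\{f=0\}\subset\R^n$. The exact sequence of the pair $(Z(p),Z(p)\cap S^{n-1})$ and Poincar\'e duality give $b(Z(p))\le2b(Y)+Cd^{n-1}$. By Proposition \ref{prop:generic} there is $a\in\Z^n$ with $|a|\le d^C$ such that $\|x-a\|^2$ is a Morse function on $Y$. A critical point at which $\partial_jf\ne0$ is a nondegenerate solution of
\[
f=0,\qquad(x_i-a_i)\partial_jf-(x_j-a_j)\partial_if=0\quad(i\ne j).
\]
We discard the $O(d^{n-1})$ solutions with a zero coordinate. For each of the others we homogenize the system and pass to the chart of its largest homogeneous coordinate.

It remains to count $W\cap[-1,1]^n$ for boundedly many systems of size $(d,C\tau)$ whose first equation satisfies \eqref{eq:origin}. If $C\tau>d$ B\'ezout's inequality suffices. Otherwise we rename $C\tau$ as $\tau$. Put $m=\sqrt{d\tau}$, $\delta=m/d$ and $\Lambda=\log(2d/\tau)$.

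Define $t_0=1$, $\rho_j=\delta+(1-t_j)/10$ and $t_{j+1}=t_j-\rho_j$. The numbers $\rho_j$ grow geometrically, so $[0,1]$ is covered by $O(\Lambda)$ intervals $[t_{j+1},t_j]\cap[0,1]$. Reflecting and taking products, we cover $[-1,1]^n$ by $O(\Lambda^n)$ boxes. Each box comes with numbers $r_1,\dots,r_n\ge\delta$ which bound its sides and satisfy $|z_i|+10r_i\le1+10\delta$ for all $z$ in the box.

Apply Proposition \ref{prop:discs}(i) to $f_1$ and a point of the box. With the resulting point $a'$ put $\iota(y)=(a'_i+6r_iy_i)_i$. The box lies in $\iota(\D_{1/2})$, and $\iota(\D_1)\subset\D_{1+10\delta}$, where $|f_1|\le e^{Cm}$. So Proposition \ref{prop:local}(ii) applies, with $Cm$ in place of $m$, for every $k\ge Cm$. Together with Proposition \ref{prop:heights} it gives
\[
\#(W\cap[-1,1]^n)\le C\Lambda^nmk^{n-1}+Cd^n\tau/k .
\]
Take $k=C'd\,\delta^{1/n}/\Lambda$. Since $n\ge2$ and $\Lambda=\log(2\delta^{-2})$, we have $k\ge Cm$ for $C'$ large. Both terms are then $O(\Lambda d^n\delta^{2-1/n})$. So is $d^{n-1}$, because $d\delta^2=\tau$.
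\end{proof}

\section{Gaussian measures on finite sets of functions}

Fix $\nu\ge1$. For $L=2k+1$ let $\cT$ be the space of real trigonometric polynomials on $\R^\nu/L\Z^\nu$ with frequencies in $\frac{2\pi}L\{-k,\dots,k\}^\nu$. Restriction to the grid $\Gamma=\Z^\nu/L\Z^\nu$ identifies $\cT$ with $\R^\Gamma$, and we use the euclidean norm of $\R^\Gamma$. By Parseval's identity and Cauchy--Schwarz:
\begin{equation}\label{eq:bern}
|\partial^\beta g(x)|\le\pi^{|\beta|}\|g\|\qquad(g\in\cT,\ x\in\R^\nu).
\end{equation}
Here and below $|\beta|$ is the order of the multi-index $\beta$. For an integer $2\le A\le L$, an \emph{$A$-cube} is a set $x_0+[0,A-1]^\nu$ with $x_0\in\Gamma$.

\begin{prop}\label{prop:jets}
For every $\eta>0$ and $r\in\mathbb N$ there are $A$ and $\kappa>0$, independent of $L$, with the following property. Let $X$ be a centered random element of $\cT$ with covariance at most the identity. Let $Q$ be an $A$-cube with
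\[
\sum_{x\in Q\cap\Gamma}\EE X(x)^2\ge\eta A^\nu .
\]
Then at some $x\in Q$ the jet $(\partial^\beta X(x))_{|\beta|\le r}$ has covariance at least $\kappa\cdot\mathrm{id}$.
\end{prop}

\begin{proof}
Fix $A$ large and assume $Q=[0,A-1]^\nu$. The covariance matrix of $X|_{Q\cap\Gamma}$ has eigenvalues in $[0,1]$, so at least $s=\lceil\eta A^\nu/2\rceil$ of them are at least $\eta/2$. Let $u_1,\dots,u_s$ be corresponding orthonormal eigenvectors. Define $G:\R^\nu\to\R^s$ by $G_i(x)=\EE[\langle u_i,X\rangle X(x)]$. For every unit vector $a\in\R^s$ the function $g=\langle a,G\rangle$ satisfies
\begin{equation}\label{eq:g}
|\partial^\beta g|\le\pi^{|\beta|}\ \text{ on }\R^\nu,\qquad\sum_{x\in Q\cap\Z^\nu}g(x)^2\ge\eta^2/4 .
\end{equation}
Moreover $|\sum\lambda_\beta\partial^\beta G_i(x)|^2\le\mathrm{Var}(\sum\lambda_\beta\partial^\beta X(x))$ for all real $\lambda_\beta$.

Suppose that no $\kappa$ works, and take counterexamples with $\kappa\to0$. By \eqref{eq:g} a subsequence of the maps $G$ converges locally with all derivatives. The limit, still called $G$, is analytic and satisfies \eqref{eq:g}. At every $x\in Q$ the vectors $\partial^\beta G(x)$, $|\beta|\le r$, are linearly dependent.

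Put $j=18\nu A$. At every $x\in Q$ the derivatives of $G$ of order less than $j$ span $\R^s$. Otherwise some $g$ as above vanishes to order $j$ at $x$. Taylor's formula then gives $|g|\le(\pi\nu A)^j/j!\le2^{-j}$ on $Q$, which contradicts \eqref{eq:g} for $A$ large.

We now use the classical argument on generalized Wronskians. Order the multi-indices by the graded lexicographic order, and work over the field of quotients of analytic functions on $\R^\nu$. Some $\partial^\beta G$ with $|\beta|\le r$ is a linear combination of earlier derivatives. By differentiation the same is true of $\partial^{\beta+\gamma}G$ for every $\gamma\in\mathbb N^\nu$. Hence the derivatives of order less than $j$ are spanned by those among them whose index is not in $\beta+\mathbb N^\nu$. There are at most $rj^{\nu-1}$ of these. So $\eta A^\nu/2\le r(18\nu A)^{\nu-1}$, which is false for $A$ large.
\end{proof}

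Let $\cA$ be a finite set of tuples $F=(F_1,\dots,F_\mu)$ of functions which are holomorphic near $\D_1\subset\C^\nu$ and real at real points. We say that $\cA$ is \emph{$(K,\eta)$-rich} if:
\begin{itemize}
\item[(a)] $\mu\le e^K$, and all the functions are bounded by $e^K$ on $\D_1$;
\item[(b)] $\max_j\max_{I^\nu}|F_j-F'_j|\ge e^{-K}$ for all distinct $F,F'\in\cA$;
\item[(c)] $\log\#\cA\ge\eta\mu K^{\nu+1}$.
\end{itemize}
Denote by $\mathbb B$ the closed unit ball of $\R^\nu$. A \emph{cell} is a pair $(j,\psi)$, where $1\le j\le\mu$ and $\psi:\mathbb B\to I^\nu$ is a smooth $1$-Lipschitz embedding. Two cells are \emph{disjoint} if their indices differ or their images are disjoint.

\begin{prop}\label{prop:main}
Fix a polynomial map $q=(q^1,\dots,q^t):\R^\nu\to\R^t$ and $\varepsilon,\eta\in(0,1)$. There are $M\in\mathbb N$ and $c,C>0$ such that the following holds for every $(K,\eta)$-rich set $\cA$ with $K\ge C$. There exist a number $0<\lambda\le e^{4K}$, tuples $S^1,\dots,S^t$, each a sum of $M$ differences of elements of $\cA$, and at least $c\mu K^\nu$ disjoint cells $(j,\psi)$ such that
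\[
\|\lambda S^i_j\circ\psi-q^i\|_{C^1(\mathbb B)}\le\varepsilon\qquad(i=1,\dots,t).
\]
On these cells each of the differences $F-F'$ used satisfies $\|\lambda(F_j-F'_j)\circ\psi\|_{C^1(\mathbb B)}\le C$.
\end{prop}

\begin{proof}
Throughout, $K$ is large in terms of the fixed data.

\emph{Step 1: truncation.} By Proposition \ref{prop:taylor}(i) there is $k=\lceil CK\rceil$ such that $\|F_j-T_kF_j\|_{C^1(I^\nu)}\le e^{-10K}$ for all $F$ and $j$. Let $L=2k+1$ and put
\[
\Phi(x)=\big(\tfrac12\cos(2\pi x_l/L)\big)_{l},\qquad v(F)=\big((T_kF_j)\circ\Phi\big)_j\in\cT^\mu .
\]
By (a), (b) and \eqref{eq:bern}, $e^{-2K}\le\|v(F)-v(F')\|\le e^{2K}$ for $F\ne F'$.

\emph{Step 2: the measure.} Consider
\[
\Theta(s)=(\#\cA)^{-2}\sum_{F,F'\in\cA}\exp\big(-\tfrac12e^{2s}\|v(F)-v(F')\|^2\big).
\]
We have $\Theta(-2K)\ge e^{-1/2}$ and, by (a) and (c),
\[
\Theta(3K)\le(\#\cA)^{-1}+\exp(-e^{2K}/2)\le2\exp(-\eta\mu K^{\nu+1}).
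\]
So $-(\log\Theta)'(s)\ge\eta\mu K^\nu/6$ for some $s\in[-2K,3K]$. Choose a pair $(F,F')$ with probability proportional to its term in $\Theta(s)$, and put $X=e^s(v(F)-v(F'))$. Then $X$ is symmetric and
\begin{equation}\label{eq:trace}
\EE\|X\|^2=-(\log\Theta)'(s)\ge3\eta_1\mu L^\nu,
\end{equation}
where $\eta_1>0$ depends only on $\eta$ and $\nu$. We also have
\begin{equation}\label{eq:subg}
\EE\,e^{\langle u,X\rangle}\le e^{\|u\|^2/2}\qquad(u\in\cT^\mu).
\end{equation}
This is proved as for gaussian measures on lattices \cite{Ban}. After completing the square, it says that $\sum_{F,F'}e^{-\|X-u\|^2/2}$ is largest at $u=0$. That holds because the sum equals
\[
\EE_\xi\Big[e^{-i\langle\xi,u\rangle}\Big|\sum_Fe^{i\langle\xi,e^sv(F)\rangle}\Big|^2\Big]
\]
for a standard gaussian vector $\xi$. In particular the covariance of $X$ is at most the identity.

\emph{Step 3: nondegenerate jets.} Pack each of the $\mu$ tori with $\lfloor L/A\rfloor^\nu$ disjoint $A$-cubes. Here $A$ is given by Proposition \ref{prop:jets} for $\eta_1$ and some $r\ge\deg q$. Each grid value of $X$ has variance at most $1$, and only $O(\mu L^{\nu-1})$ grid points are left out. By \eqref{eq:trace}, at least $\eta_1\mu(L/A)^\nu$ cubes satisfy the hypothesis of Proposition \ref{prop:jets}. Each gives a pair $(j,x)$ such that the $r$-jet of $X_j$ at $x$ has covariance at least $\kappa\cdot\mathrm{id}$.

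Discard the $O(\mu L^{\nu-1})$ pairs for which some coordinate of $x$ is within $1$ of $\frac L2\Z$. Since $X_j$ is even in each variable, we can reflect the other points into $(0,L/2)^\nu$, where $\Phi$ is an embedding. For each $j$ a unit ball contains boundedly many of them. So we can keep $c\mu K^\nu$ pairs such that points with the same index are more than $2$ apart.

\emph{Step 4: the local shape.} Using $tM$ independent copies of $X$, let each of $Y^1,\dots,Y^t$ be $M^{-1/2}$ times a sum of $M$ copies. These also satisfy \eqref{eq:subg}. Fix one of the pairs $(j,x)$. For $0<\rho<1$ consider the random map
\[
g:\mathbb B\to\R^t,\qquad g(w)=\rho^{-r}\big(Y^i_j(x+\rho w)\big)_i .
\]
The Taylor polynomial of degree $r$ of $g$ is within $\varepsilon/4$ of $q$ in $C^1(\mathbb B)$ whenever the $r$-jet of $(Y_j^i)_i$ at $x$ lies in a certain ball, of radius $c\rho^r$ and with bounded center. The covariance of this jet lies between $\kappa\cdot\mathrm{id}$ and $C\cdot\mathrm{id}$. A centered gaussian vector with this covariance falls in the ball with probability at least $4p_0$, where $p_0=c\rho^C$.

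The Taylor remainder has $C^1$-norm at most $C\rho R$, where
\[
R=\sum_{i,\beta}(1+|\beta|)\,|\partial^\beta Y^i_j(x)|/\beta!\,.
\]
By \eqref{eq:bern} and \eqref{eq:subg}, every moment of $R$ is bounded independently of $K$, $M$ and $\rho$. By Markov's inequality for a high moment, we can fix $\rho$ so small that the remainder exceeds $\varepsilon/4$ with probability at most $p_0$.

By the Berry--Esseen theorem for convex sets \cite{Bentkus}, the probability that the jet falls in the ball differs from the gaussian one by $O(\kappa^{-3/2}M^{-1/2})$. Fix $M$ so that this is at most $p_0$. Finally, outside an event of probability $p_0$, all the $tM$ copies of $X_j$ are bounded by a constant in $C^1(x+\mathbb B)$.

So all three requirements hold at $(j,x)$ with probability at least $p_0$. Hence for some outcome they hold at a fraction at least $p_0$ of the pairs. Put $\psi(w)=\Phi(x+\rho w)$ and $\lambda=\rho^{-r}M^{-1/2}e^s\le e^{4K}$. Undoing the truncation changes the $C^1$-norms by $O(e^{-6K})$, and the statement follows.
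\end{proof}

\section{Lower bounds}

For an integer $D\ge2$ and $\tau\ge\log2$, let $\cA_n(D,\tau)$ be the set of polynomials in $n$ variables of degree less than $D$ in each variable, with integer coefficients in $[0,e^\tau)$. It has at least $\exp(D^n\tau)$ elements.

\begin{prop}\label{prop:rich}
Let $\tau\le D$ and $\delta=(\tau/D)^{1/(n+1)}$. The functions $F(y)=f(e^{\delta(y-1)})$, $f\in\cA_n(D,\tau)$, form a $(K,\eta)$-rich set with $\mu=1$, $K=C\delta D$ and $\eta=\eta(n)$.
\end{prop}

\begin{proof}
Since $\tau+\log D\le C\delta D$, we have $|F|\le e^{C\delta D}$ on $\D_3$. Apply Proposition \ref{prop:arcs} with $r=\lceil8/\delta\rceil$ to a nonzero difference of two of the polynomials. It gives a point $y\in1+i[-1,1]^n\subset\D_2$ at which
\[
|F(y)-F'(y)|\ge\exp(-C\tau\delta^{-n})=e^{-C\delta D}.
\]
Now (b) follows from Proposition \ref{prop:taylor}(ii), and (c) from $D^n\tau=(\delta D)^{n+1}$.
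\end{proof}

The next theorem contains the lower bound of Theorem A, which is trivial for bounded $d$.

\begin{thm}\label{thm:lower}
Fix a closed smooth hypersurface $\Sigma\subset\R^n$. There is $c>0$ such that for $d$ large, $1\le H\le e^d$ and $N=c(d^n\log(2H))^{n/(n+1)}$:

\emph{(i)} for some $P\in\mathcal P_{n,d}(H)$ the set $Z(p)$ contains at least $N$ disjoint copies of $\Sigma$, each a union of nonsingular components;

\emph{(ii)} some system of $n$ polynomials of degree at most $d$, with integer coefficients in $[-H,H]$, has at least $N$ nondegenerate solutions in $\R^n$.
\end{thm}

\begin{proof}
For (i), shrink $\Sigma$ into the interior of $\mathbb B$ and approximate a regular equation of it by a polynomial $q$. By Thom's Isotopy Lemma we can choose $q$ and $\varepsilon$ so that every function $2\varepsilon$-close to $q$ in $C^1(\mathbb B)$ has a regular zero set, disjoint from $\partial\mathbb B$ and diffeomorphic to $\Sigma$. For (ii), let $q$ be the identity of $\R^n$. Take $\varepsilon$ so small that every map $2\varepsilon$-close to it has a nondegenerate zero.

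Let $M$ be given by Proposition \ref{prop:main}, with the $\eta$ of Proposition \ref{prop:rich}. Put
\[
D=\lfloor d/(nM)\rfloor,\qquad\tau=\min\{\log(\lfloor H\rfloor+1),\,c_0D\},
\]
with $c_0>0$ small. Then $\tau\ge c\log(2H)$. The two propositions give $c(D^n\tau)^{n/(n+1)}$ disjoint cells. For each coordinate of $q$ they also give polynomials $f_0,\dots,f_{M-1}$ with coefficients in $[-H,H]$, whose sum approximates that coordinate on these cells after rescaling.

To keep the coefficients in $[-H,H]$ we replace the sum by
\[
f(x)=\sum_{l=0}^{M-1}x_1^l\,f_l(x_1^M,x_2,\dots,x_n).
\]
The summands have disjoint supports, and $\deg f\le d$. In the coordinates $x_1=e^{\delta(y_1-1)/M}$ and $x_i=e^{\delta(y_i-1)}$ for $i\ge2$, the factors $x_1^l$ are $1+O(\delta)$ in $C^1(I^n)$. By the last assertion of Proposition \ref{prop:main} they cause an additional error $O(\delta)$ on each cell. This is at most $\varepsilon$ if $c_0$ is small. This proves (ii), and (i) follows by homogenizing $f$ to degree $d$.
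\end{proof}

Choosing $\Sigma$ with all Betti numbers $b_0,\dots,b_{n-1}$ nonzero, we see that for large $d$ Theorem A holds for each of them separately.

It remains to prove the lower bound of Theorem B. We first build a hypersurface with about $\sqrt{d\tau}$ sheets. We then place small components along the sheets.

\begin{thm}\label{thm:lowersmooth}
Let $n\ge2$ and $d^C\le H\le e^d$. There is $P\in\mathcal P_{n,d}(H)$ such that $Z(p)$ is nonsingular and has at least $cd^n(\log H/d)^{1-\frac1{2n}}$ components.
\end{thm}

\begin{proof}
Let $D=\lfloor d/C_0\rfloor$ and $\tau=\min\{C_0^{-1}\log H,\,c_0D\}$, with $C_0$ large and $c_0$ small. We may assume that $D$ is large and $\tau\ge\log d$. The constants in Steps 1--3 do not depend on $C_0$. Put
\[
\delta=\sqrt{\tau/D},\qquad m=\delta D,\qquad\Delta=\delta^{1/n},\qquad K_0=\Delta D .
\]
Then $\tau\le m\le K_0$ and $mK_0^n=D^n\tau$. Write $x=(x',t)$, with $x'=(x_1,\dots,x_{n-1})$ and $t=x_n$.

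\emph{Step 1: the sheets.} Apply Propositions \ref{prop:rich} and \ref{prop:main} in one variable, with $q(w)=w$. We get $g\in\Z[t]$ of size $(D,C\tau)$ with distinct real roots $\theta_1,\dots,\theta_\mu$, where $cm\le\mu\le m$, such that
\[
e^{-3\delta/2}\le\theta_j\le e^{-\delta/2},\qquad|g'(\theta_j)|\ge e^{-Cm}.
\]
Division by a power of $t$ preserves these properties, so we may assume $g(0)\ne0$.

Let $\sigma=e^{-C_1m}$ with $C_1$ large. On the disc $|t-\theta_j|\le3\sigma$ we have $|t|\le e^{-\delta/4}$ and $|g''|\le e^{C\tau}$, hence $|g'(t)-g'(\theta_j)|\le|g'(\theta_j)|/4$. In particular the roots $\theta_j$ are more than $3\sigma$ apart. Put $E=C_2D$, with $C_2$ a large integer, and
\[
G(x)=g(t)^2-(4x_1-1-t^2)\,t^{2E}=(g-ut^E)(g+ut^E).
\]
Here $u=\sqrt{4x_1-1-t^2}$ is holomorphic, with $1\le|u|\le2$, when $x_1$ and $t$ are within $1/10$ of $1$. For $C_2$ large, $ut^E$ and its $t$-derivative are bounded by $\sigma|g'(\theta_j)|/4$ on the above disc.

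By Rouch\'e's theorem $g-ut^E$ has exactly one zero $t=\theta_j(x_1)$ with $|t-\theta_j|<\sigma$. It depends holomorphically on $x_1$ for $|x_1-1|<1/10$, and it is real for real $x_1$. In the disc, the $t$-derivative of $g-ut^E$ is within $|g'(\theta_j)|/2$ of $g'(\theta_j)$. At the zero, the second factor of $G$ equals $2ut^E$, which has modulus at least $e^{-Cm}$. Hence for some $C_3$:
\begin{equation}\label{eq:G}
|G(x)|\ge|t-\theta_j(x_1)|^2\qquad\text{if }\ |t-\theta_j(x_1)|\le e^{-C_3m}.
\end{equation}

The polynomial $G$ has total degree $2E+2$ and is monic of that degree in $t$. It is irreducible over $\mathbb Q$, because it is linear in $x_1$ with coprime coefficients. Also $G(0,t)>0$ for all real $t$.

\emph{Step 2: polynomials on the sheets.} For $f\in\cA_n(D,\tau)$ and $y\in\D_3\subset\C^{n-1}$ put
\[
F_j(y)=f(x',\theta_j(x_1)),\qquad x'=e^{\Delta(y-1)},\qquad j=1,\dots,\mu .
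\]
This is defined because $c_0$ is small, and $|F_j|\le e^{CK_0}$. We claim that different polynomials give different tuples, and that these form a $(CK_0,\eta)$-rich set with $\nu=n-1$. Since $mK_0^n=D^n\tau$, only the separation (b) needs proof.

Let $f$ be a nonzero difference of two of the polynomials. Suppose that all the corresponding $F_j$ are bounded by $e^{-T}$ on $\D_2$, with $T>0$. The resultant
\[
R(x')=\prod_{G(x',t)=0}f(x',t)
\]
is an integer polynomial. It is nonzero because $G$ is irreducible and $\deg_tf<\deg_tG$. So the mean of $\log|R|$ over the unit torus is nonnegative.

For $x'$ on the torus each factor is at most $\|f\|_1\max(1,|t|)^D$, and $\prod\max(1,|t|)\le\|G\|_1$ by Jensen's formula. So any product of some of the factors is at most $e^{CD\tau}$. If moreover $|\arg x'|\le\Delta$, then $\mu$ of the factors are at most $e^{-T}$. Therefore
\[
0\le CD\tau-(\Delta/\pi)^{n-1}\mu T,
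\]
which gives $T\le Cm\Delta^{1-n}=CK_0$. Proposition \ref{prop:taylor}(ii) proves the claim.

Apply Proposition \ref{prop:main} with $q(w)=2\|w\|^2-1$ and $\varepsilon=1/2$. We get a polynomial $f$ of size $(nD,C\tau)$ and at least
\[
cmK_0^{n-1}=cD^n(\tau/D)^{1-\frac1{2n}}
\]
disjoint embedded $(n-1)$-balls in the real sheets $t=\theta_j(x_1)$. On each of them $f\le-e^{-CK_0}$ at the center and $f\ge e^{-CK_0}$ on the boundary.

Thicken each ball to a cylinder $|t-\theta_j(x_1)|\le\sigma'$, where $\sigma'=e^{-C_4K_0}$. For $C_4$ large the cylinders are disjoint and $f>0$ on their lateral boundaries. By \eqref{eq:G}, $G^2\ge\sigma'^4$ on their tops and bottoms. On the cylinders $0<t<1$ and $e^{-3\Delta/2}\le x_i\le e^{-\Delta/2}$ for $i<n$.

\emph{Step 3: the hypersurface.} Let $E_1=C_5D$ and $E_2=C_6D$ for large integers $C_5$ and $C_6$, chosen in this order. Let $\widehat G$ be the homogenization of $G$. With $a=E_2-2E-2$, the form
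\[
N=\widehat G^{\,2}\,(x_0^{2a}+x_n^{2a})+\sum_{i=1}^{n-1}x_i^{2E_2}
\]
is positive on $S^n$, since $\widehat G$ has no zero on $S^n$ with $x'=0$. For $C_0$ large we have $d>\max\{2E_2,E_1+nD\}$. Let $Q$ be the homogenization of $x_1^{E_1}f$ to degree $d$, and put
\[
P=N\cdot\sum_{i=0}^n\lambda_ix_i^{d-2E_2}+Q .
\]
At every point of $S^n$ the derivative of $P$ with respect to $\lambda$ is nonzero. By Sard's theorem and Proposition \ref{prop:generic}, $Z(p)$ is nonsingular for some integers $1\le\lambda_i\le d^{C(n)}$. Then $\|P\|_1\le e^{C\tau}\le H$.

We work on a cylinder, in the chart $x_0=1$. There the sum multiplying $N$ lies between $1$ and $e^{K_0}$. On the lateral boundary $P>0$, because $f>0$. On the top and bottom
\[
P\ge\sigma'^4-e^{-C_5K_0/2}\|f\|_1>0
\]
for $C_5$ large. At the center $G=0$, so
\[
P\le ne^{K_0-C_6K_0}-e^{-3C_5K_0/2-CK_0}<0
\]
for $C_6$ large. Hence the interior of every cylinder contains a component of the zero set.
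\end{proof}

\section{Applications to nests and isotopy types}

\subsection{Depth of a nest}
Let $n\ge2$, let $Z(p)$ be nonsingular, and fix $y_\infty\notin Z(p)$. Each component of $Z(p)$ cuts $S^n$ in two, and we call the side not containing $y_\infty$ its inside. A \emph{nest of depth} $k$ is a sequence of $k$ components, each inside the previous one. By \cite{DL}, a Kostlan hypersurface has a nest of depth $\alpha d$ with exponentially small probability. For integer polynomials we have a deterministic bound.

\begin{thm}\label{thm:depth}
Let $P$ have size $(d,\tau)$ with $\tau\le d$, and let $Z(p)$ be nonsingular. Then every nest of $Z(p)$ has depth at most $C\sqrt{d\tau}$.
\end{thm}

\begin{proof}
Identify $S^n$ radially with the boundary of $[-1,1]^{n+1}$. By Proposition \ref{prop:discs}(ii), every point of a facet is joined to the center of that facet by a path meeting $Z(p)$ in at most $C\sqrt{d\tau}$ points. Any two points of the sphere are joined by at most six such paths. A path from $y_\infty$ to the inside of the last component of a nest meets all the components of the nest.
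\end{proof}

\subsection{Low degree approximation of curves}

\begin{thm}\label{thm:curves}
Let $n=2$ and let $P$ be as in Theorem \ref{thm:depth}. Then $(S^2,Z(p))$ is diffeomorphic to $(S^2,Z(q))$, where $q$ is the restriction to the sphere of a real polynomial of degree at most
\[
Cd^{7/8}\tau^{5/8}\sqrt{\log(2d/\tau)} .
\]
\end{thm}

\begin{proof}
The pair is determined by the nesting forest of its ovals. Let $k$ be the maximal depth, and let $A_j$ be the number of ovals lying inside exactly $j-1$ others. We build the forest one level at a time.

At level $j$ put $A=A_j$ and $r=\lceil\sqrt A\rceil-1$. The polynomials of degree at most $r$ restrict to a space of analytic functions on $S^2$ of dimension $(r+1)^2\ge A$. So we can choose successively points $z_1,\dots,z_A\neq y_\infty$, each inside the required oval of the previous level, which impose independent conditions on this space.

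Take $\ell_i$ in the space with $\ell_i(z_l)=\delta_{il}$. Adding $1-\sum\ell_i$ to $\ell_1$, we may assume $\sum\ell_i=1$. Then $\sum_i\ell_i(x)^2\|x-z_i\|^2$ vanishes exactly at the points $z_i$, which are nondegenerate minima. Subtracting a small positive constant gives a polynomial of degree at most $4\sqrt A$ whose zero set consists of one small oval around each $z_i$.

The product of these $k$ polynomials realizes the forest. Its degree is at most $4\sum_j\sqrt{A_j}\le4\sqrt{k\,b(Z(p))}$. We conclude by Theorems \ref{thm:smooth} and \ref{thm:depth}.
\end{proof}

\begin{remark}
A curve of degree $L$ on $S^2$ has $O(L^2)$ components. So, by Theorem \ref{thm:lowersmooth} with $H=d^C$, the exponent $7/8$ cannot be replaced by any number smaller than $5/8$. In particular the degree $O(\sqrt{d\log d})$, which suffices for a typical Kostlan polynomial \cite{DL}, does not suffice for all integer polynomials with coefficients of polynomial size.
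\end{remark}

\end{document}
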